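\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem{main_theorem}{Theorem}
\newtheorem{main_corollary}[main_theorem]{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Prescribing multiple eigenvalues]{Prescribing multiple eigenvalues of plane domains and of Schr\"odinger operators on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite sequence $0=\mu_1<\mu_2\le\dots\le\mu_n$, in which a value first appearing in position $k$ occurs at most $k$ times, is the beginning of the Neumann spectrum of a smooth bounded plane domain. The same holds for Schr\"odinger operators on any closed surface and, after adding a constant, for the Dirichlet problem in the plane. The case of simple eigenvalues goes back to Colin de Verdi\`ere in 1987. Combined with a recent multiplicity bound of Chen, Long and Zhang, the result characterizes the finite initial spectra of these problems in genus zero, provided that the second eigenvalue is not triple. When it is triple, our sufficient condition differs by one from the necessary one.
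\end{abstract}

\maketitle

\section{Introduction and main results}\label{s1}

\subsection{Nodal sets, growth and multiplicities}
Let $(M,g)$ be a smooth, closed, connected surface and let $\phi_\lambda$ solve $\Delta_g\phi_\lambda+\lambda\phi_\lambda=0$. Much of nodal geometry is guided by the comparison of $\phi_\lambda$ with a polynomial of degree $\sqrt\lambda$. Donnelly and Fefferman \cite{DF} showed that the doubling exponent
$$\beta(\phi_\lambda,B)=\log\frac{\sup_B|\phi_\lambda|}{\sup_{\frac12B}|\phi_\lambda|}$$
is $O(\sqrt\lambda)$ on every metric disk $B$. Roy-Fortin \cite{RF} proved that the length of the nodal set is comparable to $\sqrt\lambda$ times the average growth on disks of wavelength radius. The bound $O(\sqrt\lambda)$ for this length, conjectured by Yau, is established in the recent preprint \cite{O}. All of these estimates have constants that depend on $g$. This paper is concerned with what remains true when the geometry is allowed to vary.

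The classical information of that kind is a bound on multiplicities. Write $\lambda_1<\lambda_2\le\lambda_3\le\cdots$ for the eigenvalues, repeated according to multiplicity. An eigenspace of dimension $m$ contains a function vanishing to order at least $\lfloor m/2\rfloor$ at any given point. Such a function has many nodal domains, whose number is limited by Courant's theorem. In this way Cheng \cite{Ch} bounded the multiplicity of $\lambda_k$ in terms of $k$ and the genus. On the sphere and on plane domains, the bound was lowered to $2k-1$ by Besson \cite{Be} and Nadirashvili \cite{N}, and improved slightly in \cite{HHN,HMN}; we refer to \cite{BH} for a detailed account. The optimal bound was found recently by Chen, Long and Zhang.

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{CLZ}}]\label{CLZ}
Consider a Schr\"odinger operator with smooth real potential on a Riemannian two-sphere, or the Dirichlet or Neumann Laplacian of a smooth bounded plane domain. For $k\ge3$, the multiplicity of $\lambda_k$ is at most $k$.
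\end{theorem}

They also show that the bound is attained. For $k=2$ the optimal bound is $3$, see \cite{Ch,N}.

\subsection{Admissible sequences}
Are there other restrictions on the bottom of the spectrum? Colin de Verdi\`ere \cite{CV1} proved that, on a closed manifold of dimension at least three, any finite sequence $0=\mu_1<\mu_2\le\dots\le\mu_n$ is the beginning of the spectrum of some metric. For the Neumann problem in the plane, he obtained every \emph{strictly} increasing sequence. To our knowledge, the planar problem with multiplicities has remained open. One could expect a large multiplicity at one level to limit those at the other levels, or to force inequalities between the eigenvalues.

Let $\mu=(\mu_1,\dots,\mu_n)$ be a real sequence with $n\ge2$ and $\mu_1<\mu_2\le\dots\le\mu_n$. We call $\mu$ \emph{admissible} if one of the following holds.
\begin{itemize}
\item[(A)] Every value that first appears in position $k$ occurs at most $k$ times.
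\item[(B)] The value $\mu_2$ occurs three times, and every larger value that first appears in position $k$ occurs at most $k-1$ times.
\end{itemize}
A self-adjoint operator \emph{realizes} $\mu$ if $\lambda_k=\mu_k$ for $1\le k\le n$ and $\lambda_{n+1}>\mu_n$.

\subsection{Results}
Our main result says that all admissible sequences occur.

\begin{main_theorem}\label{thm1}
Let $\mu$ be admissible.
\begin{itemize}
\item[(i)] If $\mu_1=0$, there is a smooth bounded plane domain whose Neumann Laplacian realizes $\mu$.
\item[(ii)] On every closed connected surface $(M,g)$, there is $V\in C^\infty(M)$ such that $-\Delta_g+V$ realizes $\mu$.
\item[(iii)] For every sufficiently large $\Lambda$, there is a smooth bounded plane domain whose Dirichlet Laplacian realizes $(\mu_1+\Lambda,\dots,\mu_n+\Lambda)$.
\end{itemize}
\end{main_theorem}

The shift in (iii) cannot be dropped, since $\lambda_2/\lambda_1$ is bounded for the Dirichlet problem \cite{AB}. The proof of Theorem \ref{thm1} does not use Theorem \ref{CLZ}. Together, the two results give the following characterization.

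\begin{main_corollary}\label{cor2}
Let $0=\mu_1<\mu_2\le\dots\le\mu_n$, where $\mu_2$ occurs at most twice, and fix a metric $g$ on $\mathbb S^2$. Each of the following is equivalent to condition \textup{(A)}:
\begin{itemize}
\item[(i)] the $\mu_k$ are the first $n$ Neumann eigenvalues of a smooth bounded plane domain;
\item[(ii)] the $\mu_k$ are the first $n$ eigenvalues of $-\Delta_g+V$ for some $V\in C^\infty(\mathbb S^2)$;
\item[(iii)] the $\mu_k$ are the first $n$ differences $\lambda_k-\lambda_1$ of Dirichlet eigenvalues of a smooth bounded plane domain.
\end{itemize}
\end{main_corollary}

For example, $\mu_k=\lfloor\log_2k\rfloor$ satisfies (A). Thus there are plane domains whose Neumann spectrum begins with
$$0,\ 1,1,\ 2,2,2,2,\ 3,3,3,3,3,3,3,3,\ \dots$$
and continues in this way for as long as one wishes. The values $1,2,3,\dots$ may be replaced by any increasing sequence of positive numbers. Given $N$, we obtain a single domain in which, for every $2\le k\le N$ and at every point, some $\lambda_k$-eigenfunction vanishes to order greater than $k/4$. Its doubling exponent on small disks around that point then exceeds $\frac k4\log2$. On a fixed closed surface, by contrast, these exponents are $O(\sqrt k)$.

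\subsection{Outline of proof and organization of the paper}
Following Colin de Verdi\`ere \cite{CV1,CV2}, we first solve the problem for a matrix on a plane graph, in a way that is stable under perturbation. We then approximate the graph by a domain. The second step uses known methods. The new part is the construction of the graph, which goes as follows.

\begin{itemize}
\item[i.] Place the numbers $\mu_k$ at $n$ sites on a line, so that any two equal numbers are separated by a smaller one. This is where (A) enters.
\item[ii.] Couple the sites weakly, through one network above the line and another below it. A repeated value remains a multiple eigenvalue exactly when all effective couplings between its sites vanish.
\item[iii.] Each effective coupling is a sum over walks, dominated by the shortest ones, and a walk changes sign when it crosses a site carrying a smaller value. We choose the edge lengths so that any two sites with equal values are joined by exactly two geodesics, of opposite signs.
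\item[iv.] Every such pair has its own parameter, which we use to balance the two geodesics.
\end{itemize}

The networks are triangular grids of the kind familiar from total positivity \cite{FZ} and electrical networks \cite{CIM}. The difficulty is in step iii, because the same two networks must serve all the eigenvalues at once.

In section \ref{s2} we state the result on graphs, Theorem \ref{graph}, and deduce part (i) of Theorem \ref{thm1}. Parts (ii) and (iii) are proved in section \ref{s3}. Section \ref{s4} contains the proof of Theorem \ref{graph}, apart from the choice of lengths, which is made in section \ref{s5}. Some questions are collected in section \ref{s6}.

\medskip
\textsc{Notation.} All functions and matrices are real. For a graph $\Gamma$ with vertex set $\V$, we denote by $\mathcal O(\Gamma)$ the set of symmetric matrices $A$ on $\R^\V$ such that, for $v\ne w$, the entry $A_{vw}$ is negative if $vw$ is an edge and zero otherwise. Functions on a domain are extended by zero. A resolvent defined on a closed subspace is extended by zero on the orthogonal complement.

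\section{The Neumann problem}\label{s2}

\stepcounter{subsection}

The main tool is the following discrete statement. Its form is a version of the weak Arnold hypothesis of \cite{CV2}.

\begin{theorem}\label{graph}
Let $\mu$ be admissible. There exist a connected planar graph $\Gamma$ with more than $n$ vertices, a compact set $\K\subset\mathcal O(\Gamma)$ and $\theta_0>0$ with the following property. If $F$ is a continuous map from $\K$ to the symmetric matrices and $\|F(A)-A\|\le\theta_0$ on $\K$, then $F(A)$ realizes $\mu$ for some $A\in\K$.
\end{theorem}

The proof is given in sections \ref{s4} and \ref{s5}. Until then, $\Gamma$ and $\K$ are fixed, and $\Gamma$ is drawn in the plane with straight edges.

\subsection{From matrices to operators}
Put $\widehat A=A-\lambda_1(A)$. A \emph{model with error $\theta$} is a family $L(A)$, $A\in\K$, of self-adjoint operators on closed subspaces of a fixed Hilbert space $\mathcal H$, with $L(A)>-1$, such that:
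\begin{itemize}
\item the resolvent $R(A)=(L(A)+1)^{-1}$ is compact and norm continuous in $A$;
\item there are isometries $J(A):\R^\V\to\mathcal H$, continuous in $A$, with
$$\|R(A)-J(A)(\widehat A+1)^{-1}J(A)^*\|\le\theta .$$
\end{itemize}

\begin{lemma}\label{transfer}
There is $\theta_1>0$ such that, for every model with error at most $\theta_1$, the operator $L(A)+\lambda_1(A)$ realizes $\mu$ for some $A\in\K$.
\end{lemma}

\begin{proof}
The eigenvalues of $(\widehat A+1)^{-1}$ are bounded below on $\K$ by some $c>0$. If the error $\theta$ is small, the spectral projection $P$ of $R(A)$ for $[c/2,\infty)$ has rank $|\V|$, is continuous in $A$, and satisfies $\|P-JJ^*\|=O(\theta)$. Hence $U=PJ(J^*PJ)^{-1/2}$ is an isometry onto the range of $P$, and $\|U-J\|=O(\theta)$. The matrix
$$F(A)=(U^*R(A)U)^{-1}-1+\lambda_1(A)$$
is continuous in $A$, and $\|F(A)-A\|=O(\theta)$. Its eigenvalues are the lowest $|\V|$ eigenvalues of $L(A)+\lambda_1(A)$. Theorem \ref{graph} now applies.
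\end{proof}

We will check the convergence of resolvents by a standard variational criterion. Let $Q_j,Q$ be closed non-negative quadratic forms on $\mathcal H$, equal to $+\infty$ outside their domains, with compact resolvents $R_j,R$. Suppose that:
\begin{itemize}
\item[(M1)] every sequence with $Q_j(u_j)+\|u_j\|^2$ bounded has a subsequence converging in $\mathcal H$, and its limit $u$ satisfies $Q(u)\le\liminf Q_j(u_j)$ along that subsequence;
\item[(M2)] every $u$ in the domain of $Q$ is the limit of a sequence $u_j$ with $Q_j(u_j)\to Q(u)$.
\end{itemize}
Then $\|R_j-R\|\to0$. Indeed, $R_jf$ is the minimizer of $Q_j(u)+\|u\|^2-2\langle f,u\rangle$, so (M1) and (M2) give $R_jf_j\to Rf$ whenever $f_j\rightharpoonup f$. We always verify these conditions along an arbitrary convergent sequence $A_j\to A$ in $\K$, which makes the convergence uniform on $\K$.

In particular, the criterion applies to the Neumann forms of uniformly bounded Lipschitz domains which satisfy a uniform cone condition and whose indicator functions converge in $L^1$. This is because such domains have uniformly bounded extension operators \cite{C}.

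\subsection{Rooms and corridors}

\begin{lemma}\label{neumann}
Let $M$ be a Riemannian surface and $\theta>0$. There are smooth connected domains $\Omega(A)$, lying in a fixed small disk of $M$ and depending smoothly on $A$, whose Neumann Laplacians form a model with error $\theta$ in $L^2(M)$.
\end{lemma}

\begin{proof}
By the Perron--Frobenius theorem, $\lambda_1(A)$ is simple and has a positive unit eigenvector $\varphi$, which depends smoothly on $A$. For an edge $e=vw$ put $\kappa_e=-A_{vw}\varphi_v\varphi_w>0$. Then
\begin{equation}\label{ground}
\langle\widehat A(\varphi f),\varphi f\rangle=\sum_{e=vw}\kappa_e(f_v-f_w)^2,\qquad f\in\R^\V .
\end{equation}
Let $D_v$ be the disk of area $a\varphi_v^2$ centred at $v$. Here $a>0$ is fixed so small that, for all $A\in\K$, the closed disks are disjoint and meet only their incident edges. Let $l_e$ be the length of the part of $e$ outside the disks. Join $D_v$ to $D_w$ by a corridor of width $\eta a\kappa_el_e$ with axis $e$, and let $\Omega_\eta$ be the union of the disks and corridors.

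We claim that the forms $Q_\eta(u)=\eta^{-1}\int_{\Omega_\eta}|\nabla u|^2$ converge as $\eta\to0$, in the sense of (M1) and (M2), to the form
$$Q\Big(\sum_vf_v1_{D_v}\Big)=a\sum_{e=vw}\kappa_e(f_v-f_w)^2 .$$
Each corridor is foliated by segments parallel to its axis, of length $l_e+O(\eta^2)$. For (M2), interpolate linearly between $f_v$ and $f_w$ on these segments.

For (M1), suppose that $Q_\eta(u)+\|u\|^2$ is bounded, and let $f_v$ be the mean of $u$ on $D_v$. The Poincar\'e and trace inequalities give
$$\|u-f_v\|_{L^2(D_v)}+\|u-f_v\|_{L^4(\partial D_v)}=O(\eta^{1/2}).$$
The mouth of a corridor has length comparable to $\eta$, so the mean of $|u-f_v|^2$ over it is $O(\eta^{1/2})$. Now apply the Cauchy--Schwarz inequality along the segments. It shows that the integral of $u^2$ over the corridor is $O(\eta)$, and that the corridor contributes at least $a\kappa_e(f_v-f_w)^2-o(1)$ to $Q_\eta(u)$. This proves the claim.

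By \eqref{ground}, the isometry $\varphi f\mapsto a^{-1/2}\sum f_v1_{D_v}$ identifies the operator of $Q$ with $\widehat A$. Also, $Q_\eta$ is unitarily equivalent to the Neumann form of $\sqrt\eta\,\Omega_\eta$. Place this domain in a conformal chart of $M$ whose conformal factor is $1$ at the origin. The Dirichlet integral is unchanged and the area element is multiplied by $1+o(1)$, so the convergence persists. For small $\eta$ we obtain a model with error $\theta/2$.

Finally, with $\eta$ fixed, round off the finitely many corners at a much smaller scale, smoothly in $A$. All these domains satisfy a uniform cone condition. Hence the resolvents are continuous in $A$, and the rounding changes them by at most $\theta/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(i)]
Apply Lemmas \ref{neumann} and \ref{transfer} with $M=\R^2$. For some $A$, the Neumann Laplacian of $\Omega(A)$, shifted by $\lambda_1(A)$, realizes $\mu$. Since its lowest eigenvalue is $\lambda_1(A)$ and $\mu_1=0$, the shift is zero.
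\end{proof}

\section{Schr\"odinger operators and the Dirichlet problem}\label{s3}

\subsection{From domains to potentials}

\begin{lemma}\label{potential}
Let $M$ be a closed surface, or a Euclidean disk with the Dirichlet condition, and let $\theta>0$. There are smooth potentials $V_A$, continuous in $A$ in the uniform norm, such that the operators $-\Delta+V_A$ form a model with error $\theta$.
\end{lemma}

\begin{proof}
Take the domains $\Omega=\Omega(A)$ of Lemma \ref{neumann}, with error $\theta/2$. Let $s$ be the signed distance to $\partial\Omega$, negative in $\Omega$. Choose $r>0$ so that, for every $A$, the set $\{|s|<4r\}$ is a regular collar in the interior of $M$. Fix smooth functions $\psi,\chi,\omega$ on $\R$ such that:
\begin{itemize}
\item $\psi=0$ on $(-\infty,0]$, $\ 0\le\psi'\le1$, and $\psi'=1$ on $[1,\infty)$;
\item $\chi=1$ on $(-\infty,2r]$ and $\chi=0$ on $[3r,\infty)$;
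\item $\omega\ge0$, $\ \omega=0$ on $(-\infty,r]$ and $\omega=1$ on $[2r,\infty)$.
\end{itemize}
For large $\tau$ put $b=\tau\psi'(\tau s)\chi(s)\nabla s$ and
$$Q_\tau(u)=\int_M|\nabla u+ub|^2+\tau\omega(s)u^2 .$$
This is the form of $-\Delta+V_A$, with $V_A=|b|^2-\operatorname{div}b+\tau\omega(s)$. It suffices to show that $Q_\tau$ converges to the Neumann form of $\Omega$ as $\tau\to\infty$.

For (M2), extend $u\in H^1(\Omega)$ to $\tilde u\in H^1(M)$ supported in $\{s<r/2\}$, and put $u_\tau=e^{-\psi(\tau s)}\tilde u$. Then $\nabla u_\tau+u_\tau b=e^{-\psi(\tau s)}\nabla\tilde u$, and dominated convergence applies.

For (M1), note that $Q_\tau(u)\ge\int_\Omega|\nabla u|^2$. So we only need to show that $\int_{M\setminus\Omega}u^2\to0$ when $Q_\tau(u)+\|u\|^2$ is bounded. On $\{s\ge2r\}$ this is clear. On $\{0<s<2r\}$, the function $G=\partial_su+\tau\psi'(\tau s)u$ is bounded in $L^2$. Integrate this equation along the normals, using $\psi(\tau s)-\psi(\tau s')\ge\tau(s-s')-1$ for $0\le s'\le s$. Young's inequality gives
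$$\|u\|_{L^2(\{0<s<2r\})}\le C\tau^{-1/2}\|u\|_{L^2(\partial\Omega)}+C\tau^{-1}\|G\|_{L^2},$$
and the right-hand side tends to zero by the trace inequality in $\Omega$.
\end{proof}

Theorem \ref{thm1}(ii) follows from Lemmas \ref{potential} and \ref{transfer}, with $V=V_A+\lambda_1(A)$.

\subsection{From potentials to holes}
We now replace the potential by many small holes, as in \cite{RT,CM}. We include the argument, which is that of \cite{CM}, because we need it to be uniform in $A$.

\begin{proof}[Proof of Theorem \ref{thm1}(iii)]
Apply Lemma \ref{potential} in the unit disk $\mathbb D$, with error $\theta_1/2$. Let $\Lambda$ be any number such that
$$U=V_A+\lambda_1(A)+\Lambda\ge1\qquad\text{for all }A\in\K .$$
For small $h>0$, consider the points $x\in h\mathbb Z^2$ whose square cell of side $h$ lies in $\mathbb D$. Remove from $\mathbb D$ the closed disks centred at these points, with radii $r_x=\exp(-2\pi/(h^2U(x)))$. The resulting smooth domain $\Omega_h$ varies continuously with $A$, and so does its Dirichlet resolvent.

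Define $\chi_h(z)=\log(|z-x|/r_x)/\log(h/2r_x)$ on the annuli $r_x<|z-x|<h/2$. Extend it by $0$ in the holes and by $1$ elsewhere. Then $\chi_h\rightharpoonup1$ in $H^1(\mathbb D)$. Moreover,
$$\int\nabla\chi_h\cdot\nabla v=\langle\nu_h,v\rangle,\qquad v\in H^1_0(\Omega_h),$$
where $\nu_h$ is uniform on each circle $|z-x|=h/2$, with mass
$$\frac{2\pi}{\log(h/2r_x)}=h^2U(x)(1+o(1)).$$
The means of $v$ over this circle and over its cell differ by at most $C\|\nabla v\|_{L^2(\text{cell})}$. Therefore $\nu_h\to U$ in $H^{-1}(\mathbb D)$.

Let $f_h\rightharpoonup f$ in $L^2$, and let $u_h\in H_0^1(\Omega_h)$ solve $-\Delta u_h=f_h$. Along a subsequence, $u_h\to u$ weakly in $H^1_0(\mathbb D)$ and strongly in $L^2$. Testing with $\zeta\chi_h$, where $\zeta\in C_0^\infty(\mathbb D)$, gives
$$\int f_h\zeta\chi_h=\int\chi_h\nabla u_h\cdot\nabla\zeta+\langle\nu_h,\zeta u_h\rangle-\int u_h\nabla\zeta\cdot\nabla\chi_h .$$
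In the limit we get $-\Delta u+Uu=f$. The argument is unchanged if $A$ varies along a convergent sequence. Thus $(-\Delta_{\Omega_h})^{-1}\to(-\Delta+U)^{-1}$ in norm, uniformly on $\K$.

By the functional calculus, for small $h$ the operators $-\Delta_{\Omega_h}-\Lambda-\lambda_1(A)$ form a model with error $\theta_1$. By Lemma \ref{transfer}, $-\Delta_{\Omega_h}-\Lambda$ realizes $\mu$ for some $A$.
\end{proof}

\section{Plane graphs with prescribed spectrum}\label{s4}

This section is devoted to Theorem \ref{graph}. We assume (A) until subsection \ref{triple}.

\subsection{A row of sites}
Arrange the terms of $\mu$ in a row $E_1,\dots,E_n$ so that
\begin{equation}\label{sep}
\text{between any two equal entries there is a smaller one.}
\end{equation}
To do so, insert the values in increasing order. When we reach a value that first appears in position $k$, the row has $k-1$ entries. It therefore has $k$ gaps, counting both ends. By (A), we can put the copies of the new value in different gaps.

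We call the indices $1,\dots,n$ \emph{sites}. The \emph{parent} $p(x)$ of a site $x$ is the first site $y>x$ with $E_y<E_x$, if there is one. A pair of sites $i<j$ is \emph{resonant} if $E_i=E_j$. By \eqref{sep}, every resonant pair satisfies $i<p(i)<j$.

Working from right to left, give each site a sign $\sigma(x)=\pm1$, so that
$$\sigma(x)=-\sigma(p(x))\quad\text{whenever $x$ has a parent.}$$
A \emph{chain} from $i$ to $j$ is a sequence of sites $i=x_0<x_1<\dots<x_r=j$. Given numbers $c(x,y)$ for $x<y$, the \emph{cost} of the chain is $\sum_tc(x_{t-1},x_t)$.

\begin{proposition}\label{costs}
There are real numbers $c(x,y)$, $1\le x<y\le n$, with the following properties.
\begin{itemize}
\item[(C1)] If $x<x'<y<y'$ and $\sigma(x)=\sigma(x')$, then
$$c(x,y)+c(x',y')>c(x,y')+c(x',y).$$
\item[(C2)] For every resonant pair $i<j$, exactly two chains from $i$ to $j$ have minimal cost, namely $(i,j)$ and $(i,p(i),j)$.
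\end{itemize}
\end{proposition}

The proof is presented in section \ref{s5}. Condition (C1) is a strict Monge inequality, and it is what allows us to realize the costs in the plane.

\subsection{The graph and its geodesics}\label{geo}
Place the site $x$ at the point $(x,0)$. For $1\le x<y\le n$, add an \emph{auxiliary} vertex
$$v_{xy}=\Big(\frac{x+y}2,\ \sigma(x)\,\frac{y-x}2\Big).$$
The \emph{row} of $x$ is the path $x,v_{x,x+1},v_{x,x+2},\dots,v_{xn}$. For each site $y$ and each sign, the corresponding \emph{column} is the path through the vertices $v_{xy}$ for which $x<y$ has that sign, in order of increasing $x$, followed by $y$. Let $\Gamma$ be the union of the rows and columns.

Rows and columns are straight segments of slope $\pm1$. In each half-plane the rows are parallel, the columns are parallel, and a row meets a column only at a vertex. Hence $\Gamma$ is a connected plane graph.

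Put $c(x,x)=0$. Give the row edge entering $v_{xy}$ from the left the cost $c(x,y)-c(x,y-1)$, and give every column edge the cost $0$. The \emph{length} of an edge is
$$\ell(e)=N\cdot(\text{horizontal extent of }e)+(\text{cost of }e),$$
where $N$ is a large constant. Horizontal extents are at least $1/2$, so we may assume that $\ell(e)>2$ for all $e$.

Let $\gamma_{xy}$ be the path that follows the row of $x$ to $v_{xy}$, and then the column to $y$. Its cost is $c(x,y)$, and all its interior vertices are auxiliary.

\begin{lemma}\label{geodesics}
If $N$ is large, every geodesic from a site $i$ to a site $j>i$ moves from left to right. If the pair is resonant, there are exactly two geodesics, namely $\gamma_{ij}$ and $\gamma_{i,p(i)}\gamma_{p(i),j}$.
\end{lemma}

\begin{proof}
A path from $i$ to $j$ that makes a step to the left has total horizontal extent at least $j-i+1$. There are finitely many simple paths, so for large $N$ such a path is longer than $\gamma_{ij}$. Among paths that move from left to right, comparing lengths is the same as comparing costs.

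Consider such a path from a site $x$ to a site $y$ which meets no other site. It stays in one half-plane and follows rows and columns alternately. Let $x=x_1<\dots<x_r$ be its rows and $y_1<\dots<y_r=y$ its columns. All the $x_t$ have the same sign, and $x_t<y_{t-1}$ for $t\ge2$. The cost of the path is
$$c(x,y_1)+\sum_{t=2}^r\big(c(x_t,y_t)-c(x_t,y_{t-1})\big).$$
By (C1), the term of index $t$ is greater than $c(x,y_t)-c(x,y_{t-1})$. So the cost exceeds $c(x,y)$ unless $r=1$, in which case the path is $\gamma_{xy}$.

It follows that a geodesic is a concatenation of paths $\gamma_{xy}$ along a chain of minimal cost. The lemma now follows from (C2).
\end{proof}

\subsection{Balancing the geodesics}\label{balance}
Put $\mu_\infty=\mu_n+1$, and let $\rho$ be the least distance between distinct numbers among $\mu_1,\dots,\mu_n,\mu_\infty$. We use one parameter $d_x\in[-\rho/4,\rho/4]$ for each site, and one parameter $t_{ij}>0$ for each resonant pair. For all other pairs $x\le y$, set $t_{xy}=1$.

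Give the row edge entering $v_{xy}$ the weight $w_e=t_{xy}/t_{x,y-1}$, and give column edges the weight $1$. The product of the weights along $\gamma_{xy}$ is then $t_{xy}$. For small $\varepsilon>0$ define
$$A_\varepsilon(d,t)=D-W\in\mathcal O(\Gamma).$$
Here $W$ has the entry $w_e\varepsilon^{\ell(e)}$ on each edge $e$. The matrix $D$ is diagonal, with entry $E_x+d_x$ at the site $x$ and entry $\mu_\infty$ at the auxiliary vertices.

For a value $E$ of the sequence, let $C$ be the set of sites with $E_x=E$, and let $C'$ be the set of all other vertices. For a symmetric matrix $X$ with $\|X-D\|<\rho/4$, the Schur complement
$$S^E(X)=(X-E)_{CC}-X_{CC'}\big((X-E)_{C'C'}\big)^{-1}X_{C'C}$$
is well defined, and its kernel has the same dimension as that of $X-E$. Moreover, the $k$-th eigenvalue of $X$ is at distance less than $\rho/2$ from the $k$-th term of $\mu_1,\dots,\mu_n,\mu_\infty,\dots,\mu_\infty$. Consequently,
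\begin{equation}\label{criterion}
X\text{ realizes }\mu\text{ as soon as }S^E(X)=0\text{ for every value }E .
\end{equation}

Expanding the inverse in a Neumann series gives, for $i,j\in C$,
\begin{equation}\label{walks}
S^E(A_\varepsilon)_{ij}=d_i\delta_{ij}-\sum_\gamma\varepsilon^{\ell(\gamma)}\prod_{e\in\gamma}w_e\prod_{v\text{ interior to }\gamma}\frac1{D_{vv}-E}.
\end{equation}
The sum is over the walks $\gamma$ of positive length from $i$ to $j$ whose interior vertices lie in $C'$. Edges and vertices are counted with repetition. The walks with at least $r$ edges contribute $O(\varepsilon^{2r})$, uniformly for $(d,t)$ in a compact set. So only the geodesics contribute to the leading term as $\varepsilon\to0$.

Define $\Psi_\varepsilon(X)$ to be the vector with components
$$S^{E_x}(X)_{xx}\quad(x\text{ a site}),\qquad\varepsilon^{-\dist(i,j)}S^{E_i}(X)_{ij}\quad(i<j\text{ resonant}).$$
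By \eqref{walks} and Lemma \ref{geodesics}, $\Psi_\varepsilon(A_\varepsilon(d,t))$ converges locally uniformly to the vector with components
\begin{equation}\label{limit}
d_x,\qquad-\alpha_{ij}t_{ij}+\frac{\beta_{ij}}{E_i-E_{p(i)}-d_{p(i)}} .
\end{equation}
Here $\alpha_{ij}$ and $\beta_{ij}$ are positive constants, namely powers of $(\mu_\infty-E_i)^{-1}$. We used that neither $(i,p(i))$ nor $(p(i),j)$ is resonant, so that the second geodesic has weight $1$. The two terms in \eqref{limit} have opposite signs because $E_{p(i)}<E_i$.

Put $t^*_{ij}=\beta_{ij}/(\alpha_{ij}(E_i-E_{p(i)}))$, and let $\mathcal B$ be the box
$$|d_x|\le\rho/4,\qquad t^*_{ij}/2\le t_{ij}\le2t^*_{ij}.$$
On $\mathcal B$, the fraction in \eqref{limit} lies between $\frac45\alpha_{ij}t_{ij}^*$ and $\frac43\alpha_{ij}t^*_{ij}$. Hence each component of \eqref{limit} takes strictly opposite signs on the two faces of $\mathcal B$ where the corresponding parameter is extremal.

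Fix $\varepsilon$ so small that $\|W\|<\rho/8$ on $\mathcal B$ and that $\Psi_\varepsilon\circ A_\varepsilon$ has the same sign property. Put $\K=A_\varepsilon(\mathcal B)$. If $\theta_0$ is small enough and $F$ is as in Theorem \ref{graph}, then the continuous map $\Psi_\varepsilon\circ F\circ A_\varepsilon$ still has this property. By the Poincar\'e--Miranda theorem, it vanishes at some point of $\mathcal B$. In view of \eqref{criterion}, this proves Theorem \ref{graph} under condition (A).

\subsection{A triple second eigenvalue}\label{triple}
Suppose now that (B) holds. Removing one copy of $\mu_2$ leaves a sequence satisfying (A), for which we carry out the construction above. Let $z$ be the site carrying $\mu_1$, and let $i_0<z<j_0$ be the two sites carrying $\mu_2$.

Replace $z$ by four vertices $z^-,z^+,u,u'$, joined by the five edges $z^\pm u$, $z^\pm u'$ and $uu'$. Attach the column edges that ended at $z$ to $z^-$, and the row edge that started at $z$ to $z^+$. The new graph is planar. We treat $z^\pm$ as auxiliary vertices.

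In the span of $u$ and $u'$, use the orthonormal basis
$$z=(u+u')/\sqrt2,\qquad o=(u-u')/\sqrt2 .$$
In this basis, define the matrix as follows. The diagonal entries at $z$ and $o$ are $\mu_1+d_z$ and $\mu_2+d_o$, and the entry between $z$ and $o$ is zero. The entries between $z$ and $z^\pm$ are $-\varepsilon$, and those between $o$ and $z^\pm$ are $-s_\pm\varepsilon$. The new parameters satisfy $|d_o|\le\rho/4$ and $|s_\pm|\le s_0<1$. In the original basis, all five new edges have negative entries, so the matrix belongs to $\mathcal O(\Gamma)$.

Thus $o$ behaves as an extra site with value $\mu_2$. It is joined to $z^\pm$ by edges of length $1$, whose weights $s_\pm$ may have either sign. Shorten by $1$ each old edge now attached to $z^\pm$, so that left-to-right paths through $z$ keep their length. For large $N$ the geodesics are then the same as before, except that each passage through $z$ may be replaced by a passage through $o$.

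This changes the limit \eqref{limit} only when $p(i)=z$. In that case $\beta_{ij}$ acquires two more positive factors, and we define $t^*_{ij}$ with the new value. If also $E_i>\mu_2$, there is an additional term of size $O(s_0^2)$. For small $s_0$, the signs on the faces of the box are unchanged.

There are three new components, corresponding to the entries $(o,o)$, $(i_0,o)$ and $(o,j_0)$ of $S^{\mu_2}$. Their normalized limits are
$$d_o,\qquad-s_-g_-(d,t),\qquad-s_+g_+(d,t),$$
where $g_\pm$ are sums over left-to-right geodesics. Every site strictly between $i_0$ and $z$, or between $z$ and $j_0$, carries a value greater than $\mu_2$. So all terms of these sums are positive, and $g_\pm>0$. The sign property therefore holds on the enlarged box, and we conclude as in subsection \ref{balance}. \qed

\section{Proof of Proposition \ref{costs}}\label{s5}

We construct the costs in two steps. The first creates the ties between $(i,j)$ and $(i,p(i),j)$, and rules out the chains whose last intermediate site lies beyond $p(i)$. The second penalizes the remaining chains without disturbing the ties.

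\subsection{Creating the ties}
We define preliminary costs $c_0(\cdot,j)$ by induction on $j$. Let $I_j$ be the set of sites $i<j$ with $E_i=E_j$. By \eqref{sep}, the intervals $[i,p(i)]$, $i\in I_j$, are pairwise disjoint and lie to the left of $j$. For $x<j$ put
$$f_j(x)=\begin{cases}
p(i)+\dfrac{x-i}{n}&\text{if }x\in[i,p(i)]\text{ and }\sigma(x)=\sigma(i)\text{ for some }i\in I_j,\\[2mm]
x&\text{otherwise.}
\end{cases}$$
Then $f_j(x)\ge x$ for all $x$, and $f_j$ is strictly increasing on the sites of each sign. Since $i$ and $p(i)$ have opposite signs, we also have
\begin{equation}\label{tie}
f_j(i)=f_j(p(i))=p(i),\qquad i\in I_j .
\end{equation}
Set
$$c_0(x,j)=T_jf_j(x)+\begin{cases}c_0(x,p(x))&\text{if }x\in I_j,\\0&\text{otherwise.}\end{cases}$$
The last term has already been defined, since $p(x)<j$ for $x\in I_j$. The constant $T_j$ will be taken large in comparison with all the costs $c_0(x,y)$ with $y<j$. Below, $O(1)$ denotes a quantity that is bounded independently of $T_j$.

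If $x<x'<j$ have the same sign, then $c_0(x',j)-c_0(x,j)\to+\infty$ as $T_j\to\infty$. So (C1) holds for $c_0$ with $y'=j$, once $T_j$ is large.

Next, let $i\in I_j$. The parent $p(i)$ does not belong to $I_j$. By \eqref{tie}, the chains $(i,j)$ and $(i,p(i),j)$ therefore have the same $c_0$-cost,
$$T_j\,p(i)+c_0(i,p(i)).$$
A chain from $i$ to $j$ whose last intermediate site $z$ satisfies $z>p(i)$ has $c_0$-cost
$$T_jf_j(z)+O(1)\ge T_j(p(i)+1)+O(1).$$
We take $T_j$ so large that all these chains are strictly more expensive than the two tied ones. This completes the inductive step.

\subsection{Penalizing the other chains}
For a site $z$, define its \emph{block} by
$$B(z)=\{x\le z:\ E_t>E_z\text{ for all }t\text{ with }x\le t<z\}.$$
This is an interval of sites with right endpoint $z$. The following properties are immediate from the definition.
\begin{itemize}
\item[i.] If $y\in B(z)$, then $B(y)\subset B(z)$.
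\item[ii.] If $x$ has a parent, then $x\in B(p(x))$.
\item[iii.] If $x\in B(z)$ and $x\ne z$, then $x$ has a parent and $z\ge p(x)$.
\end{itemize}
For $x<y$, let $q(x,y)$ be the number of blocks that contain $y$ but not $x$.

\begin{lemma}\label{penalty}
If $x<x'<y<y'$, then $q(x,y)+q(x',y')\ge q(x,y')+q(x',y)$. If $i<j$ is resonant, then every chain from $i$ to $j$ has $q$-cost at least $q(i,j)$. Equality holds for $(i,p(i),j)$, and it can hold only if all intermediate sites are at least $p(i)$.
\end{lemma}

\begin{proof}
We check the first inequality for one block at a time. Let $a$ be the left endpoint of the block. If $a\le x$, the block contributes nothing. If $a>x'$, it contributes equally to both sides. If $x<a\le x'$, it contributes nothing to the terms with $x'$. In that case it contains $y$ whenever it contains $y'$, so its contribution to $q(x,y)$ is at least its contribution to $q(x,y')$.

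A chain is increasing and blocks are intervals, so a chain enters each block at most once. Its $q$-cost is therefore the number of blocks that meet the chain and do not contain $i$. This number is at least $q(i,j)$. Equality holds exactly when every block containing an intermediate site also contains $i$ or $j$.

By (i) and (ii), a block containing $p(i)$ contains $i$. So equality holds for $(i,p(i),j)$. Conversely, suppose that equality holds, and let $z$ be an intermediate site. The block $B(z)$ does not contain $j$, because $j>z$. Hence it contains $i$, and (iii) gives $z\ge p(i)$.
\end{proof}

\subsection{Conclusion}
Put $c=c_0+Tq$, where $T$ is large. Property (C1) holds for $c_0$, and by Lemma \ref{penalty} it holds for $c$.

Let $i<j$ be resonant. The chains $(i,j)$ and $(i,p(i),j)$ have the same $c_0$-cost and the same $q$-cost. Consider any other chain from $i$ to $j$. If its $q$-cost exceeds $q(i,j)$, it is more expensive once $T$ is large, since there are finitely many chains. Otherwise, all its intermediate sites are at least $p(i)$. As the chain is neither $(i,j)$ nor $(i,p(i),j)$, its last intermediate site is greater than $p(i)$. It is then more expensive by the choice of $T_j$. This proves (C2). \qed

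\section{Discussion}\label{s6}

\subsection{The remaining borderline case}
Theorems \ref{CLZ} and \ref{thm1} decide every finite sequence except those of one kind. These are the sequences in which $\mu_2$ is triple and some later value, first appearing in position $k$, occurs exactly $k$ times. We have not settled this case. Some such sequences do occur, as the multiplicities $1,3,5$ of the round sphere show. In our construction, the extra site $o$ of subsection \ref{triple} cannot serve as a parent, which accounts for the loss of one in (B).

\begin{question}
Is every choice of four eigenvalues with multiplicities $1,3,5,10$ realized by a Schr\"odinger operator on $\mathbb S^2$?
\end{question}

\subsection{Metrics without a potential}
The edge weights of our graphs range over many orders of magnitude. Corridors and potentials can reproduce them, because the faces of the graph can be made insulating. The proof gives no way to do this with a metric alone on a closed surface of genus zero.

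\begin{question}
Which admissible sequences with $\mu_1=0$ are realized by the Laplace--Beltrami operator of a metric on $\mathbb S^2$?
\end{question}

\end{document}
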